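\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tp}{\otimes}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\h}{\mathbf{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Ann}{\mathcal{A}}
\newcommand{\Oc}{\mathcal{O}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}
\title{Spectrum of the massive open XXZ chain\\ with arbitrary boundary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Baxterized solutions of the reflection equation with the Hecke R-matrix of $U_q\bigl(gl(2)\bigr)$
give the XXZ chain with arbitrary magnetic fields at its ends.
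For every anisotropy $\Delta>1$ we prove that each eigenvalue of a long chain is, up to a vanishing error, the sum of an
explicit vacuum energy, energies of boundary bound states, and energies of spinons.
We count the levels of each kind and show that the spinon bands are filled.
This gives the exact surface energy and the exact spectral gap.
The proof uses neither the Bethe ansatz nor any assumption on the location of zeros.
\end{abstract}
{\small \underline{Key words}: Reflection equation, open spin chain, inversion relation, spectral gap.}

\section{Introduction}
In this paper we determine the spectrum, for large length, of the open chain built from the Hecke R-matrix
of $U_q\bigl(gl(2)\bigr)$ and two arbitrary numerical solutions of the reflection equation.
Kulish and Mudrov \cite{KM} baxterized constant solutions of that equation. The purpose of such formulas is to feed
Sklyanin's construction \cite{Skl} of integrable chains with boundaries, and so to compute what
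a boundary does to the spectrum. We carry out this last step rigorously in the antiferromagnetic regime $\Delta>1$.

The answer has long been predicted. The spinon gap goes back to \cite{dCG}. For fields along the
anisotropy axis, the surface energy and the boundary bound states were derived in \cite{BH,JKKKM,KS,GDT}.
For general fields there is no Bethe reference state. The eigenvalues are then characterized by functional equations
\cite{CYSW,KMN,MaN}, and surface energies were derived in \cite{PR,QCYSW}.
These derivations rest on unproved assumptions, such as the pattern of Bethe roots, or of zeros of the eigenvalues, in the low
lying states. The rigorous results known to us include the energy per site \cite{YY}, condensation of real Bethe roots
\cite{Koz}, N\'eel order \cite{ADW}, and a gap for the related singlet chains of large spin \cite{BMNU}.
We know of no earlier proof of the value of the gap, even for free ends, or of the surface energy for general fields.

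Here is the problem in detail. Fix $q=e^\eta>1$ and put $\Delta=\cosh\eta$, $\omega=q-q^{-1}$.
For arbitrary $\h_L,\h_R\in\mathbb R^3$ consider the operator
\begin{equation}\label{H}
H=\frac12\sum_{j=1}^{n-1}\Bigl(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta(\sigma^z_j\sigma^z_{j+1}-1)\Bigr)
+\frac12\,\h_L\cdot\sigma_1+\frac12\,\h_R\cdot\sigma_n
\end{equation}
on $(\C^2)^{\tp n}$. With a field $\h$ associate the function
\begin{equation}\label{Dh}
D(u)=\frac{s+2}4-\frac{s-2}{\omega^2}\Bigl(h_z^2+\frac{s+2}{4}(h_x^2+h_y^2)\Bigr),\qquad s=u+u^{-1}.
\end{equation}
It is concave in $s$, equal to $1$ at $s=2$, and non-negative at $s=-2$. Hence it is proportional to
$\prod_\pm(1-a_\pm u)(1-a_\pm/u)$ with $-1\le a_-\le0\le a_+<1$. The two fields give four such numbers $a_1,\dots,a_4$. Define
\begin{gather*}
\ve(v)=\sinh\eta\sum_{m\in\Z}\frac{v^m}{\cosh m\eta},\qquad
f(a)=\sinh\eta\Bigl(\frac{a}{a-1}+\sum_{m\ge1}\frac{(a/q)^m}{\cosh m\eta}\Bigr),\\
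E_n=-n\sinh\eta\sum_{m\in\Z}\frac{q^{-|m|}}{\cosh m\eta}
+2\sinh\eta\sum_{m\ge1}\frac{1-q^{-2m}}{\cosh 2m\eta}+\sum_{i=1}^4f(a_i).
\end{gather*}
The function $\ve(e^{i\theta})$ is a positive multiple of the Jacobi function $\mathrm{dn}$ with nome $q^{-1}$. Its range is the
interval $[m_-,m_+]$, where $m_+=\ve(1)$ and
$$
m_-=\ve(-1)=\sinh\eta\prod_{j\ge1}\tanh^2\frac{j\eta}2>0 .
$$
An index $i$ is called a {\em boundary mode} if $|a_i|>q^{-1}$. Let $I$ be the set of modes and $p=|I|$.
The energy of a mode is $\ve_i=f(1/a_i)-f(a_i)=\ve(qa_i)$. It lies in $[0,m_-)$ if $a_i<0$ and exceeds $m_+$ if $a_i>0$.
It is zero only for $a_i=-1$, which occurs exactly when $h_z=0$.
Finally, put $\tau=1$ if $h_{L,z}h_{R,z}>0$ and $\tau=0$ otherwise.

We prove that, for large $n$, {\em every} eigenvalue of $H$ has the form
\begin{equation}\label{main}
E=E_n+\sum_{i\in J}\ve_i+\sum_{j=1}^k\ve(e^{i\theta_j})+O\Bigl(e^{-cn}+k\,\frac{\log^2n}{n^2}\Bigr)
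\end{equation}
with a subset $J\subset I$, an integer $k\ge0$ and real $\theta_j$ (Theorem \ref{thm_main}).
A pair $(J,k)$ occurs exactly $\binom{n+1-p}{k}$ times if $k+|J|\equiv n+\tau \bmod 2$, and does not occur otherwise
(Theorem \ref{thm_count}). For fixed $k$, the energy given by any choice of the $\theta_j$ is approached as $n\to\infty$ (Theorem \ref{thm_fill}).

We follow the inversion relation method \cite{Str,Bax}, in the form where an energy is read off from
the zeros of an eigenvalue of the transfer matrix \cite{KSZ,QCYSW}. What that method has lacked is control of the remainder.
We show that the remainder is exponentially small in operator norm. It is bounded on
the boundary of an annulus, by unitarity of the fused R-matrix of \cite{KRS}, and it has a zero of order $2n$ inside.
A Hilbert--Schmidt version of the inversion relation for the closed chain appears in \cite{IMP}.
Our estimate also holds for complex boundary parameters, and these are used to count the levels and to create spinons.
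The range $|\Delta|\le1$ and higher rank are not treated here.

Section \ref{s2} recalls the transfer matrix. Section \ref{s3} contains the estimate and the proof of (\ref{main}).
In Section \ref{s4} we find which levels occur. Section \ref{s5} gives applications.

\section{The open Hecke chain}\label{s2}
\subsection{Baxterized boundary matrices}
Let $V=\C^2$ with its standard scalar product, and let $P$ be the flip of $V\tp V$. The real symmetric matrix
$$
R=q(e_{11}\tp e_{11}+e_{22}\tp e_{22})+e_{12}\tp e_{21}+e_{21}\tp e_{12}+\omega\,e_{11}\tp e_{22}
$$
satisfies $R^2=\omega R+1$. Put $R(u)=R-uR^{-1}$ and $r(u)=PR(u)$. Then $r(u)$ solves the Yang--Baxter equation, and
\begin{equation}\label{unit}
R(1)=\omega,\quad R(u)^*=R(\bar u),\quad R(u)R(u^{-1})=\rho(u):=(q-u/q)\bigl(q-1/(qu)\bigr).
\end{equation}
The matrices $R(q^2)$ and $R(q^{-2})$ are non-zero multiples of complementary orthogonal projections $\Pi$ and $1-\Pi$.

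The constant reflection equations at the left and right ends are solved by
$$
A_L=\begin{pmatrix}0&\beta_L\\ \beta_L'&\kappa_L\end{pmatrix},\qquad
A_R=\begin{pmatrix}\kappa_R&\beta_R\\ \beta_R'&0\end{pmatrix}.
$$
Each obeys $A^2=\kappa A+\beta\beta'$. Its baxterization, by the quadratic case of \cite{KM} with $x=1/u$, is
$$
K(u)=\zeta+\kappa u+(u^{-1}-u)A,\qquad \zeta\in\C .
$$
These are the K-matrices of \cite{dVGR}. One has
\begin{equation}\label{D}
K(u)K(u^{-1})=D(u):=(\zeta+\kappa u)(\zeta+\kappa/u)-\beta\beta'(u-u^{-1})^2 .
\end{equation}
The {\em physical} values of the parameters are
\begin{equation}\label{phys}
\kappa_L=\frac12-\frac{h_{L,z}}\omega,\quad \kappa_R=\frac12+\frac{h_{R,z}}\omega,\quad
\zeta=1-\kappa,\quad \beta=\overline{\beta'}=\frac{h_x-ih_y}{2\omega}.
\end{equation}
For them (\ref{D}) coincides with (\ref{Dh}), and
$$
H=\sum_{j=1}^{n-1}(R_{j,j+1}-q)+\omega(A_L-\kappa_L/2)_1+\omega(A_R-\kappa_R/2)_n .
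$$

\subsection{The transfer matrix}
Let $\tilde K(u)=G\,K_L(u/q^2)\,G$ with $G=\mathrm{diag}(q^{1/2},q^{-1/2})$. A direct check gives
\begin{equation}\label{dual}
\tr_0\,\tilde K(u)_0R_{01}(u^2)=(q^2-u^2/q^2)\,K_L(u)_1 .
\end{equation}
Put $M_0(u)=r_{0n}(u)\cdots r_{01}(u)$. Its full transpose is $\hat M_0(u)=r_{10}(u)\cdots r_{n0}(u)$. Define
\begin{align}
t(u)&=u^{-n}\,\tr_0\,\tilde K(u)_0\hat M_0(u)K_R(u)_0M_0(u)\label{t1}\\
&=u^{-n}\,\tr_0\,\tilde K(u)_0R_{01}(u)\cdots R_{n-1,n}(u)K_R(u)_nR_{n-1,n}(u)\cdots R_{01}(u).\label{t2}
\end{align}
Up to a diagonal gauge transformation of the auxiliary space, this is Sklyanin's transfer matrix written in a multiplicative variable.
We use two of its standard properties, valid for all complex boundary parameters \cite{Skl,CYSW,KMN}:
\begin{equation}\label{std}
[t(u),t(v)]=0,\qquad t(q^2/u)=t(u).
\end{equation}
Introduce
\begin{gather*}
\alpha(u)=\frac{q^2-u^2/q^2}{q-u^2/q}\,u^{-n}(q-u/q)^{2n},\qquad
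\phi(u)=(q^2-u^2/q^2)(q^2-u^{-2}/q^2)D_L(u)D_R(u),\\
\Theta(u)=\rho(u^2)\rho(u)^{-2n}\,t(u)t(u^{-1})-\phi(u).
\end{gather*}
The next two facts are also known \cite{Skl,CYSW}. We include proofs to fix the normalization.

\begin{propn}\label{known}
{\rm(a)} $\Theta(u)$ has a zero of order at least $2n$ at $u=1$.

{\rm(b)} For physical parameters, $t(u)=\alpha(u)\bigl(1-(u-1)H/\sinh\eta+O((u-1)^2)\bigr)$.
\end{propn}
\begin{proof}
(a) In (\ref{t2}) replace the argument of $R_{j-1,j}$ by $uz_j$ to the left of $K_R$ and by $u/z_j$ to the right of it.
Let $S(u)$ be the product of the factors between the two $R_{01}$. By (\ref{dual}),
$$
t(z_1)=z_1^{-n}\omega(q^2-z_1^2/q^2)K_L(z_1)S(z_1),\quad
t(z_1^{-1})=z_1^{n}\omega(q^2-z_1^{-2}/q^2)S(z_1^{-1})K_L(z_1^{-1}).
$$
By (\ref{unit}) and (\ref{D}), the equality
$\rho(u^2)t(u)t(u^{-1})=\phi(u)\prod_j\rho(uz_j)\rho(u/z_j)$ therefore holds at $u=z_1^{\pm1}$.
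For generic $z_j$, permuting them conjugates $t$, by the Yang--Baxter equation. So the equality holds at all $2n$ points $z_j^{\pm1}$.
Now let $z_j\to1$.

(b) To first order at $u=1$ we have $R(u)/(q-u/q)=1+(1-u)(R-q)/\omega$ and $K(u)=1+(1-u)(2A-\kappa)$.
To the same order, the two normalized factors $R_{01}(u)$ in (\ref{t2}) combine into one normalized factor $R_{01}(u^2)$. Apply (\ref{dual}).
\end{proof}

By an {\em eigenvalue} $\la(u)$ of $t$ we mean a joint eigenvalue of the family $t(u)$. Counted with algebraic multiplicity, there are $2^n$ of them,
and they depend continuously on the parameters. By (\ref{std}), $\la$ is a polynomial in $x=u/q+q/u$.
The annulus $1<|u|<q^2$ doubly covers the inside $\mathcal E$ of an ellipse in the $x$-plane, and
the circle $|u|=q$ covers the segment $[-2,2]$. We write $N(\la)$ for the number of zeros of $\la$ in $\mathcal E$.
For physical parameters, the eigenvalues of $H$ are the numbers
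\begin{equation}\label{energy}
E=\mathsf E[\la]-\mathsf E[\alpha],\qquad \mathsf E[g]:=-\sinh\eta\cdot g'(1)/g(1),
\end{equation}
where the derivative is taken in $u$.

\section{Solving the inversion relation}\label{s3}
Below, $C$ and $c$ are positive constants that depend neither on $n$ nor on the eigenvalue.

\subsection{Preparatory lemmas}
\begin{lemma}\label{fused}
Let $q\ge q_0>1$, $|u|=q^{-1}$ and $v=q^2u$. The operators $M_0(u)M_{0'}(v)$ and $\hat M_0(u)\hat M_{0'}(v)$
have norm at most $Cq^C n\,|\rho(u)|^n$, where $C$ depends only on $q_0$.
\end{lemma}
\begin{proof}
Put $L=r_{0j}(u)r_{0'j}(v)$ and $L'=r_{0j}(v)r_{0'j}(u)$. The Yang--Baxter equation gives
$R_{00'}(q^2)L'=LR_{00'}(q^2)$ and $R_{00'}(q^{-2})L=L'R_{00'}(q^{-2})$, that is,
$$
\Pi L'=L\Pi,\qquad (1-\Pi)L=L'(1-\Pi).
$$
Thus, for the orthogonal decomposition of $V_0\tp V_{0'}$ defined by $\Pi$, the operator $L$ is upper triangular,
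$L'$ is lower triangular, and their diagonal blocks coincide.

By (\ref{unit}), $r(w)^*=\rho(\bar w)\,r(1/\bar w)^{-1}$. Since $1/\bar u=v$, we get $L'^*=|\rho(u)|^2L^{-1}$.
Comparing diagonal blocks, we see that each diagonal block of $L$ is $|\rho(u)|$ times a unitary operator.
The off-diagonal blocks of $L$ and $L'$ have norm at most $Cq^C|\rho(u)|$, because $|\rho(u)|\ge(q-q^{-2})(q-1)$.

Now $M_0(u)M_{0'}(v)$ is a product of $n$ operators $L$. Its off-diagonal block is a sum of $n$ terms,
each containing one off-diagonal factor. This proves the first bound. The second operator is the transpose of a product
of $n$ operators $L'$, with the auxiliary spaces exchanged.
\end{proof}

Put $\ell_w(u)=(1-w/u)(1-wu/q^2)$. This is a linear function of $x$ vanishing at $u=w$.

\begin{lemma}\label{WH}
Let $g$ be a polynomial in $x$ with no zeros on $|u|=1$. Let $v_j+v_j^{-1}$ be its zeros in $\mathcal E$. Write
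$\log\bigl(g(u)g(u^{-1})\bigr)=\sum_{m\in\Z}\gamma_mu^m$ on $|u|=1$. Then
$$
\mathsf E[g]=\sinh\eta\sum_{m\ge1}m\gamma_m\tanh m\eta+\sum_j\ve(v_j).
$$
\end{lemma}
\begin{proof}
Both sides are additive under multiplication of polynomials. If $g$ has no zeros in $\mathcal E$, then
$\log g=c_0+\sum_{m\ge1}c_m(u^{-m}+q^{-2m}u^m)$. Hence $\gamma_m=c_m(1+q^{-2m})$ and $g'(1)/g(1)=-\sum mc_m(1-q^{-2m})$, as required.
If $g=\ell_{qv}$ with $q^{-1}<|v|<q$, then $m\gamma_m=-q^{-m}(v^m+v^{-m})$ and
$$
\mathsf E[g]=\sinh\eta\Bigl(1+\sum_{m\ge1}q^{-m}(v^m+v^{-m})\Bigr).
$$
The claim follows from $q^{-m}(1+\tanh m\eta)=1/\cosh m\eta$.
\end{proof}

\subsection{The estimate}
Let $\Ann=\{q^{-1}\le|u|\le q\}$. We measure distances in $\Ann$ in the coordinate $\log u$, and call
$d(u)=\eta-\bigl|\log|u|\bigr|$ the {\em depth} of $u$. The function $s=u+u^{-1}$ maps $\Ann$ onto a closed ellipse.
Let $B(u)$ be a conformal map of this ellipse onto the unit disc that vanishes at $s=2$, regarded as a function of $u$.
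It has a double zero at $u=1$ and no other zeros. For fixed $q$,
\begin{equation}\label{B}
|B(u)|\le e^{-c\,d(u)},\qquad u\in\Ann .
\end{equation}
By the Schwarz lemma, $|B(u)|\le4/(\omega-2)$ on $|u|=1$ when $\omega>6$.

\begin{propn}\label{est}
Let $q\ge q_0>1$, and let the boundary parameters range over a bounded subset of $\C^8$. Then
$$
\|\Theta(u)\|\le Cq^Cn^2\,|B(u)|^n,\qquad u\in\Ann .
$$
\end{propn}
\begin{proof}
The Yang--Baxter equation implies
$$
M_0(u)\,r_{00'}(uv)\,\hat M_{0'}(v)=\hat M_{0'}(v)\,r_{00'}(uv)\,M_0(u).
$$
The partial transpose of $r(w)$ consists of two diagonal entries $1-w$ and a $2\times2$ block with determinant $(1-w)(q^2-w/q^2)$.
Inverting it, we express $(1-uv)(q^4-uv)M_{ij}(u)\hat M_{kl}(v)$ as a linear combination of products of entries of $\hat M(v)$ and $M(u)$, in that order.
Substitute this into the product of two expressions (\ref{t1}). Then
$$
(1-uv)(q^4-uv)(uv)^n\,t(u)t(v)
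$$
is a linear combination of products of an entry of $\hat M_0(u)\hat M_{0'}(v)$ and an entry of $M_0(u)M_{0'}(v)$.
The coefficients do not depend on $n$. They are Laurent polynomials in $u,v,q$ and polynomials in the boundary parameters.

Take $|u|=q^{-1}$ and $v=q^2u$. Then $|uv|=1$, $t(v)=t(u^{-1})$ by (\ref{std}), and
$(1-uv)(q^4-uv)=-q^4u^2\rho(u^2)$. Lemma \ref{fused} gives $\|\Theta(u)\|\le Cq^Cn^2$.
The same holds for $|u|=q$, since $\Theta(u)=\Theta(u^{-1})$.
By Proposition \ref{known}(a), $\Theta/B^n$ is holomorphic on $\Ann$. Apply the maximum principle.
\end{proof}

\begin{corollary}\label{zeros}
Fix $q$ and a compact set of boundary parameters on which $D_LD_R\not\equiv0$. There is $C_1$ with the following property.
Let $n$ be large and $C_1\log n/n\le\delta\le1$. If $u\in\Ann$ has depth at least $\delta$ and distance at least $\delta$
from the zeros of $D_LD_R$, then every eigenvalue satisfies
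\begin{equation}\label{inv}
\bigl|\rho(u^2)\rho(u)^{-2n}\la(u)\la(u^{-1})-\phi(u)\bigr|<|\phi(u)| .
\end{equation}
In particular, $\la(u)\ne0$.
\end{corollary}
\begin{proof}
The function $D_LD_R$ has at most eight zeros, so $|\phi(u)|\ge c\delta^8$. The left-hand side is at most $Cn^2e^{-cn\delta}$, by Proposition \ref{est} and (\ref{B}).
\end{proof}

Suppose that $D_LD_R$ has simple zeros $b^{\pm1}$ inside $\Ann$. By (\ref{inv}) and Rouch\'e's theorem, $\la(u)\la(u^{-1})$ has
exactly one zero near $b$. So $\la$ has a zero near exactly one of the points $b$, $b^{-1}$. We say that this zero is {\em pinned} there.
For multiple zeros the same holds with multiplicities.

\subsection{The main theorem}
\begin{thm}\label{thm_main}
Fix $q>1$ and $\h_L,\h_R\in\mathbb R^3$. For large $n$, every eigenvalue of $H$ has the form
$$
E=E_n+\sum_{i\in J}\ve_i+\sum_{j=1}^k\ve(v_j)+O(e^{-cn}),\qquad \bigl|\log|v_j|\bigr|\le C\,\frac{\log n}n ,
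$$
where $J\subset I$ and $k\ge0$. Consequently (\ref{main}) holds with $\theta_j=\arg v_j$.
\end{thm}
\begin{proof}
Choose $\varrho\in(1,q)$ with $|a_i|>\varrho^{-1}$ for all $i\in I$, and let $\la$ be an eigenvalue of $t$.
In the annulus $\varrho^{-1}\le|u|\le\varrho$ the remainder in Proposition \ref{est} is exponentially small. By Rouché's theorem,
applied on circles of exponentially small radius, $\la$ has exactly $p$ zeros there, of the form
$$
u_i=w_i+O(e^{-cn}),\qquad w_i\in\{a_i,a_i^{-1}\},\quad i\in I .
$$
Let $J$ be the set of $i$ with $w_i=a_i^{-1}$. If $a_i=-1$ or $a_i=a_j$, this involves a choice that does not affect the formula.
We call the other zeros of $\la$ in $\mathcal E$ {\em free} and denote them by $v_j+v_j^{-1}$, $j=1,\dots,k$.
They obey the stated bound, by Corollary \ref{zeros}.

Put $g=\la/\prod_{i\in I}\ell_{u_i}$. Its zeros in $\mathcal E$ are the free ones. On the circles $|u|=\varrho^{\pm1}$,
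Proposition \ref{est} gives $g(u)g(u^{-1})=\mathrm{const}\cdot F(u)\bigl(1+O(e^{-cn})\bigr)$, where
$$
F(u)=\alpha(u)\alpha(u^{-1})\,
\frac{\prod_{i\notin I}(1-a_iu)(1-a_i/u)}{\prod_{i\in I}(1-w_iu/q^2)\bigl(1-w_i/(q^2u)\bigr)} .
$$
Between the circles both sides are holomorphic and $F$ has no zeros, so the estimate holds there too.
Hence the coefficients $\gamma_m$ of Lemma \ref{WH} differ from those of $\log F$ by $O(e^{-cn}\varrho^{-m})$.

We compute $E=\mathsf E[g]+\sum_i\mathsf E[\ell_{u_i}]-\mathsf E[\alpha]$ factor by factor.
A factor $(1-wu)(1-w/u)$ of $F$, with $|w|<1$, contributes $-\sinh\eta\sum_{m\ge1}w^m\tanh m\eta=f(w)$ to $\mathsf E[g]$.
\begin{itemize}
\item An index $i\notin I$ contributes $f(a_i)$.
\item An index $i\in I$ contributes $\mathsf E[\ell_{w_i}]-f(w_i/q^2)=f(w_i)$, up to $O(e^{-cn})$.
This is $f(a_i)$ for $i\notin J$ and $f(a_i)+\ve_i$ for $i\in J$.
\item A factor $1-wu$ of $\alpha$ contributes $f(w)-\mathsf E[1-wu]=-\sinh\eta\sum_{m\ge1}(qw)^m/\cosh m\eta$.
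Here $w=q^{-2}$ occurs with exponent $2n$, in addition $w=\pm q^{-2}$ occur with exponent $1$, and $w=\pm q^{-1}$ with exponent $-1$.
The factor $u^{-n}$ contributes $-n\sinh\eta$.
\end{itemize}
The last item adds up to the first two terms of $E_n$. The free zeros contribute $\sum_j\ve(v_j)$.

Finally, $E$ is real and $\ve$ is real on the unit circle. So we may replace $\ve(v_j)$ by its real part, which equals
$\ve(e^{i\theta_j})+O(\log^2|v_j|)$.
\end{proof}

\section{On completeness of the levels found}\label{s4}
\subsection{A complex family of boundaries}
At the left end put
$$
\zeta=1+b_1b_2,\qquad \kappa=-b_1-b_2,\qquad \beta=\gamma b_1,\qquad \beta'=-b_2/\gamma,
$$
with a fixed $\gamma\ne0$. Then $D(u)=\prod_{i=1,2}(1-b_iu)(1-b_i/u)$. Do the same at the right end with $b_3,b_4$.
The K-matrices are affine in each $b_i$, and rescaling them does not move the zeros of eigenvalues.
We thus obtain a compact holomorphic family, parametrized by $\bb\in(\PP^1)^4$, to which Corollary \ref{zeros} applies uniformly.

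Up to a common factor, $\zeta$, $\kappa$ and $\beta\beta'$ are determined by $D$ together with the choice of the square root
$(\zeta-\kappa)/(\zeta+\kappa)$ of $D(-1)/D(1)$. In the family this ratio is $\prod_{i=1,2}(1+b_i)/(1-b_i)$.
So the physical chain corresponds to a point with $b_i=a_i^{\pm1}$, where one of the two numbers is inverted at each end with $\zeta<\kappa$.
If $\beta\ne0$, we choose $\gamma$ to match (\ref{phys}). If $\beta=0$, we also scale the remaining off-diagonal entry to zero, which does not change $D$.

Let $\nu(\bb)$ be the number of $i$ with $|b_i|>1$. By (\ref{phys}), $\nu\equiv\tau\bmod2$ at the physical point if $h_{L,z}h_{R,z}\neq0$.

\begin{lemma}\label{count}
Suppose that $|b_i|\ne1$ for all $i$. Then for large $n$
\begin{equation}\label{Z}
\sum_\la X^{N(\la)}=\tfrac12\Bigl((1+X)^{n+1}+(-1)^{n+\nu(\bb)}(1-X)^{n+1}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
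The number $N(\la)$ is minus the winding number of $\la$ along $|u|=1$. It is constant under any deformation during which
$\|\Theta\|<|\phi|$ on that circle. Move each $b_i$ to $0$ or $\infty$ without meeting the unit circle, and then scale $\beta,\beta'$ to zero.
By Proposition \ref{est}, this is allowed for large $n$. After rescaling we have $\kappa_L,\kappa_R\in\{0,1\}$, $\zeta=1-\kappa$, $D_L=D_R=1$ and
$\kappa_L+\kappa_R\equiv\nu(\bb)\bmod2$.

Next increase $q$ to infinity. On $|u|=1$ the function $|\phi|$ is bounded below, and $|B|$ is bounded away from $1$ and is $O(q^{-1})$.
So Proposition \ref{est} allows this deformation for all $n$ beyond a bound independent of $q$.

Label the basis of $V$ by $\pm$. As $q\to\infty$, the matrix $R(u)/q$ tends to the diagonal matrix with entry $u$ at $(-,+)$ and entries $1$ elsewhere.
The matrix $\tilde K(u)/q$ tends to $u^{-\kappa_L}$ times the projection onto the basis vector $s_0=(-1)^{\kappa_L}$. Also $K_R(u)=u^{-\kappa_R\sigma^z}$.
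By (\ref{t2}), $q^{-2n-1}t(u)$ tends to a diagonal matrix whose entry at $(s_1,\dots,s_n)$ is $u^{-N}$, where
$$
N=n+\kappa_L+\kappa_Rs_n-2\,\#\{0\le j<n:\ (s_j,s_{j+1})=(-,+)\}.
$$
Put $s_{n+1}=-(-1)^{\kappa_R}$. Then $N$ is the number of $j\in[0,n]$ with $s_j=s_{j+1}$. Every subset of these $n+1$ bonds
whose size is congruent to $n+\kappa_L+\kappa_R$ modulo $2$ arises exactly once, and no other subset arises. This gives (\ref{Z}).
\end{proof}

\subsection{Multiplicities}
\begin{thm}\label{thm_count}
For large $n$, the pairs $(J,k)$ in Theorem \ref{thm_main} can be chosen so that a pair occurs $\binom{n+1-p}{k}$ times if
$k+|J|\equiv n+\tau\bmod2$, and does not occur otherwise.
\end{thm}
\begin{proof}
Perturb the physical point $\bb$ slightly, so that the $2p$ points $b_i^{\pm1}$, $i\in I$, are distinct and off the unit circle, and $\nu(\bb)\equiv\tau$.
For large $n$, this does not change the number of free zeros of an eigenvalue, and its pinned zeros stay near the same points $a_i^{\pm1}$.
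Now $J$ is defined without ambiguity: it is the set of $i$ whose pinned zero lies outside the unit circle.
Let $Z_J(X)$ be the sum of $X^k$ over the eigenvalues with the given $J$.

Take $T\subset I$. For each $i\in T$ move $b_i$ to $b_i^{-1}$ within the annulus $\varrho^{-1}<|b_i|<\varrho$, keeping the $2p$ points distinct.
No zero crosses the circle $|u|=\varrho$, so $k$ does not change. Each pinned zero follows its own point $b_i$ or $b_i^{-1}$.
Thus $J$ is replaced by the symmetric difference $J\triangle T$, and $\nu$ changes by $|T|$ modulo $2$. Lemma \ref{count} gives
$$
\sum_{J\subset I}X^{|J\triangle T|}Z_J(X)=\tfrac12\Bigl((1+X)^{n+1}+(-1)^{n+\tau+|T|}(1-X)^{n+1}\Bigr).
$$
The matrix of this linear system is the $p$-th tensor power of $\left(\begin{smallmatrix}1&X\\X&1\end{smallmatrix}\right)$, so it is invertible over $\C(X)$.
Since $\sum_J(\pm1)^{|J|}X^{|J\triangle T|}=(\pm1)^{|T|}(1\pm X)^p$, the solution is
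$$
Z_J(X)=\tfrac12\Bigl((1+X)^{n+1-p}+(-1)^{n+\tau+|J|}(1-X)^{n+1-p}\Bigr).\qedhere
$$
\end{proof}

\subsection{Filling the bands}
In this subsection $\delta=n^{-1/2}$. The following lemma says that almost real zeros cannot drift in a holomorphic family.

\begin{lemma}\label{harnack}
Fix $l\ge0$. Let one coordinate $b$ of $\bb$ vary in a domain $\Oc$, which may depend on $n$. Let $b',b''\in\Oc$ be such that
$h(b'')\ge n^{-C}h(b')$ for all positive harmonic functions $h$ on $\Oc$.
Suppose that for each $b\in\Oc$ we are given a collection $\mathcal S(b)$ of at most $n^C$ eigenvalues, each with $l$ marked zeros $x_1,\dots,x_l$
within $C\delta$ of $[-2,2]$. Suppose also that the collection and the marking are preserved by continuation in $\Oc$.
Then for every member of $\mathcal S(b')$ there is a member of $\mathcal S(b'')$ with the same marked zeros up to order and up to $o(1)$.
\end{lemma}
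\begin{proof}
Let $\xi_j$ be the real parts of the marked zeros of the given member. For any member put
$$
\Gamma=\sum_{m=1}^l\Bigl(\sum_jx_j^m-\sum_j\xi_j^m\Bigr)^2 .
$$
Each bracket is bounded and has imaginary part $O(\delta)$, so $|\mathrm{Im}\,\Gamma|\le C_2\delta$. The sum
$\sum_{\la\in\mathcal S(b)}\exp(-\Gamma/C_2\delta)$ is single valued and continuous in $b$. It is holomorphic off a discrete set, hence everywhere.
Each term has argument in $[-1,1]$, so the real part $h$ of the sum is a positive harmonic function.

The given member has $\Gamma=O(\delta^2)$, whence $h(b')\ge c$ and $h(b'')\ge cn^{-C}$. Therefore some member of $\mathcal S(b'')$ has
$\mathrm{Re}\,\Gamma=O(\delta\log n)$. For this member all the brackets tend to zero. The first $l$ power sums determine an unordered $l$-tuple
continuously, and the lemma follows.
\end{proof}

\begin{thm}\label{thm_fill}
Fix $J\subset I$, $k\ge0$ and real $\theta_1,\dots,\theta_k$. As $n\to\infty$ with $n+\tau\equiv k+|J|\bmod2$, the operator $H$ has an eigenvalue
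$$
E_n+\sum_{i\in J}\ve_i+\sum_{j=1}^k\ve(e^{i\theta_j})+o(1).
$$
\end{thm}
\begin{proof}
The eigenvalues of $H$ are Lipschitz in the fields, uniformly in $n$, and $E_n$ and $\ve_i$ are continuous in the fields.
So we may assume that $\beta_L\beta_R\ne0$, that the $a_i$ are distinct, and that $|a_i|\ne1,q^{-1}$.

We first describe how to move one coordinate $b=b_i$ away from $0$, while each of the others stays at $0$, at $\infty$, or at its physical value.
To move it away from $\infty$, exchange $b$ and $b^{-1}$ in what follows. Consider the domains
$$
\Oc_0=\{\log|b|<-\eta+5\delta\},\qquad \Oc_1=\{d(b)>3\delta\}\setminus Y,\qquad \Oc_\infty=\{\log|b|>\eta-5\delta\}.
$$
Here $Y$ is a union of small fixed closed discs around $\pm1$ and around those $b_j^{\pm1}$, $j\ne i$, that lie in $\Ann$.
For points at distance at least $\delta$ from the boundary of one of these domains, Harnack's constant is bounded by a power of $n$.

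Over $\Oc_0$ and $\Oc_\infty$, mark the zeros with $|u|\le q$ and $\log|u|>\eta-6\delta$. Over $\Oc_1$, mark those with $|u|\le q$ and $\log|u|>\eta-\delta$.
Zeros are counted in the variable $x$. By Corollary \ref{zeros}, all other zeros in $\mathcal E$ are pinned, and they stay away from the marked ones.
In each domain let $\mathcal S(b)$ consist of the eigenvalues with a given number $l$ of marked zeros and with a given choice
between $b_j$ and $b_j^{-1}$ for each pinned zero. This collection is preserved by continuation. By Lemma \ref{count}, it has $O(n^{l+4})$ members.

Start from an eigenvalue at $b=0$ with $l$ marked zeros, and apply Lemma \ref{harnack} in up to three steps.
\begin{enumerate}
\item In $\Oc_0$, pass to any fixed point with $|b|<q^{-1}$, or to a point $b=q^{-1}e^{4\delta+i\psi}$. In the second case
choose $\psi$ so that $2\cos\psi$ is away from the marked zeros. The new eigenvalue then has no zero near $u=b^{-1}$, so it has a zero pinned at $b$.
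\item In $\Oc_1$, pass to any fixed point, or to a point $b=qe^{-4\delta+i\theta}$. The zero stays pinned at $b$. It lies in $\mathcal E$ exactly when $|b|>1$.
\item The point $qe^{-4\delta+i\theta}$ belongs to $\Oc_\infty$, where this zero counts as marked. In $\Oc_\infty$, pass to $b=\infty$.
\end{enumerate}
At each step the marked zeros change by $o(1)$. So a full passage from $0$ to $\infty$, or back, adds one marked zero near any prescribed point $2\cos\theta$.

Now let $\bb^*$ be the physical point. Define $\bb^0\in\{0,\infty\}^4$ by taking $b^0_i$ on the same side of the unit circle as $b_i^*$ if $i\notin J$,
and on the other side if $i\in J$. Then $\nu(\bb^0)\equiv\tau+|J|\equiv n+k$.
Invert the first coordinate of $\bb^0$ $k$ times. At the resulting point $\nu\equiv n$, so Lemma \ref{count} provides an eigenvalue with no zeros in $\mathcal E$.
After $k$ full passages of the first coordinate we have an eigenvalue at $\bb^0$ with zeros near $2\cos\theta_1,\dots,2\cos\theta_k$.

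Finally move each $b_i$ in turn from $b_i^0$ to $b_i^*$, using step 1 for $i\notin I$ and steps 1 and 2 for $i\in I$.
The zero pinned in this process lies in $\mathcal E$ exactly when $i\in J$. We obtain an eigenvalue of the physical chain with the required $J$ and
the required free zeros. Its energy is given by Theorem \ref{thm_main}.
\end{proof}

\section{Applications}\label{s5}
Since $m_->0$, only boundedly many spinons are present at a bounded distance from $E_n$.
Theorems \ref{thm_main}, \ref{thm_count} and \ref{thm_fill} therefore give the following.

\begin{corollary}\label{limit}
Let $\Delta>1$, let $\h_L,\h_R$ be arbitrary, and let $n\to\infty$ with fixed parity.
\begin{enumerate}
\item The limit points of the spectra of $H-E_n$ form the set
$$
\bigcup_{k+|J|\equiv n+\tau}\Bigl(\,\sum_{i\in J}\ve_i+[km_-,km_+]\Bigr),
$$
and each point of this set is a limit along the whole sequence.
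\item The ground state energy is $E_n+O(e^{-cn})$ if $n+\tau$ is even. If $n+\tau$ is odd, it is $E_n+\mu+o(1)$, where $\mu$ is the least of
$m_-$ and the $\ve_i$.
\item Suppose that $n+\tau$ is even and $h_{L,z}h_{R,z}\ne0$. Then the ground state is unique for large $n$. The gap tends to the sum of the two smallest
entries of the list $m_-,\,m_-,\,(\ve_i)_{i\in I}$.
\end{enumerate}
\end{corollary}

For a field along the $z$-axis, one of $a_\pm$ is zero and the other is $(|h_z|-\sinh\eta)/(|h_z|+\sinh\eta)$.
A boundary mode exists exactly when $|h_z|<\Delta-1$ or $|h_z|>\Delta+1$. These are the critical fields found in \cite{JKKKM,KS}.

For a field in the $xy$-plane, $a_-=-1$, and $a_+$ is the root in $[0,1)$ of $(1-a)^2|\h|^2=4a\sinh^2\eta$.
If both fields are of this kind, in particular if both ends are free, there are two modes of zero energy.
Then exactly two eigenvalues equal $E_n+O(e^{-cn})$, however strong the fields are. The distance from them to the rest of the spectrum tends to $m_-$.

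The choice $K_L=K_R=1$ corresponds to $\h_L=-\h_R=(0,0,\sinh\eta)$. Here all $a_i$ vanish and $\tau=0$.
In this case $H=-\sum_je_j$, where $e_j=q-R_{j,j+1}$ generate the Temperley--Lieb algebra with loop weight $q+q^{-1}$.
If $q+q^{-1}=2S+1$, the same algebra acts on a chain of spins $S$ by $e_j=(2S+1)P^{(0)}_{j,j+1}$, where $P^{(0)}$ is the projection onto the singlet.
The algebra is semisimple, and both chains contain all of its simple modules. For even $n$, the module without through-lines occurs once in each chain,
and all other modules occur more than once \cite{BB,Ku}. Thus Corollary \ref{limit} transfers to the second chain.

\begin{corollary}
Let $S\ge1$ and $2\cosh\eta=2S+1$. For large even $n$, the operator $-(2S+1)\sum_{j=1}^{n-1}P^{(0)}_{j,j+1}$ has a unique ground state.
Its spectral gap tends to $2\sinh\eta\prod_{j\ge1}\tanh^2(j\eta/2)$.
\end{corollary}
For $S=1$ this operator differs by a constant from the biquadratic Hamiltonian $-\sum_j(\mathbf S_j\cdot\mathbf S_{j+1})^2$.
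The limit is then $0.17317\ldots$, the value predicted in \cite{BB,Kl}.

\begin{thebibliography}{QCYSW}
\small
\bibitem[ADW]{ADW} M. Aizenman, H. Duminil-Copin, S. Warzel, Dimerization and N\'eel order in different quantum spin chains through a shared loop representation, Ann. Henri Poincar\'e 21 (2020), 2737.
\bibitem[BB]{BB} M. N. Barber, M. T. Batchelor, Spectrum of the biquadratic spin-1 antiferromagnetic chain, Phys. Rev. B 40 (1989), 4621.
\bibitem[BH]{BH} M. T. Batchelor, C. J. Hamer, Surface energy of integrable quantum spin chains, J. Phys. A 23 (1990), 761.
\bibitem[Bax]{Bax} R. J. Baxter, The inversion relation method for some two-dimensional exactly solved models in lattice statistics, J. Stat. Phys. 28 (1982), 1.
\bibitem[BMNU]{BMNU} J. Bj\"ornberg, P. M\"uhlbacher, B. Nachtergaele, D. Ueltschi, Dimerization in quantum spin chains with $O(n)$ symmetry, Commun. Math. Phys. 387 (2021), 1151.
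\bibitem[CYSW]{CYSW} J. Cao, W.-L. Yang, K. Shi, Y. Wang, Off-diagonal Bethe ansatz solutions of the anisotropic spin-1/2 chains with arbitrary boundary fields, Nucl. Phys. B 877 (2013), 152.
\bibitem[dCG]{dCG} J. des Cloizeaux, M. Gaudin, Anisotropic linear magnetic chain, J. Math. Phys. 7 (1966), 1384.
\bibitem[dVGR]{dVGR} H. J. de Vega, A. Gonz\'alez-Ruiz, Boundary K-matrices for the six vertex and the $n(2n-1)$ $A_{n-1}$ vertex models, J. Phys. A 26 (1993), L519.
\bibitem[GDT]{GDT} S. Grijalva, J. De Nardis, V. Terras, Open XXZ chain and boundary modes at zero temperature, SciPost Phys. 7 (2019), 023.
\bibitem[IMP]{IMP} E. Ilievski, M. Medenjak, T. Prosen, Quasilocal conserved operators in the isotropic Heisenberg spin-1/2 chain, Phys. Rev. Lett. 115 (2015), 120601.
\bibitem[JKKKM]{JKKKM} M. Jimbo, R. Kedem, T. Kojima, H. Konno, T. Miwa, XXZ chain with a boundary, Nucl. Phys. B 441 (1995), 437.
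\bibitem[KS]{KS} A. Kapustin, S. Skorik, Surface excitations and surface energy of the antiferromagnetic XXZ chain by the Bethe ansatz approach, J. Phys. A 29 (1996), 1629.
\bibitem[KMN]{KMN} N. Kitanine, J.-M. Maillet, G. Niccoli, Open spin chains with generic integrable boundaries: Baxter equation and Bethe ansatz completeness from SOV, arXiv:1401.4901.
\bibitem[Kl]{Kl} A. Kl\"umper, New results for $q$-state vertex models and the pure biquadratic spin-1 Hamiltonian, Europhys. Lett. 9 (1989), 815.
\bibitem[KSZ]{KSZ} A. Kl\"umper, A. Schadschneider, J. Zittartz, Inversion relations, phase transitions and transfer matrix excitations for special spin models in two dimensions, Z. Phys. B 76 (1989), 247.
\bibitem[Koz]{Koz} K. K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, Commun. Math. Phys. 357 (2018), 1009.
\bibitem[Ku]{Ku} P. P. Kulish, On spin systems related to the Temperley--Lieb algebra, J. Phys. A 36 (2003), L489.
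\bibitem[KM]{KM} P. P. Kulish, A. I. Mudrov, Baxterization of solutions to reflection equation with Hecke R-matrix, Lett. Math. Phys. 75 (2006), 151.
\bibitem[KRS]{KRS} P. P. Kulish, N. Yu. Reshetikhin, E. K. Sklyanin, Yang--Baxter equation and representation theory I, Lett. Math. Phys. 5 (1981), 393.
\bibitem[MN]{MaN} J. M. Maillet, G. Niccoli, On separation of variables for reflection algebras, arXiv:1904.00852.
\bibitem[PR]{PR} B. Pozsgay, O. R\'akos, Exact boundary free energy of the open XXZ chain with arbitrary boundary conditions, J. Stat. Mech. (2018), 113102.
\bibitem[QCYSW]{QCYSW} Y. Qiao, J. Cao, W.-L. Yang, K. Shi, Y. Wang, Exact surface energy and helical spinons in the XXZ spin chain with arbitrary non-diagonal boundary fields, Phys. Rev. B 103 (2021), L220401.
\bibitem[Skl]{Skl} E. K. Sklyanin, Boundary conditions for integrable quantum systems, J. Phys. A 21 (1988), 2375.
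\bibitem[Str]{Str} Yu. G. Stroganov, A new calculation method for partition functions in some lattice models, Phys. Lett. A 74 (1979), 116.
\bibitem[YY]{YY} C. N. Yang, C. P. Yang, One-dimensional chain of anisotropic spin-spin interactions I, II, Phys. Rev. 150 (1966), 321 and 327.
\end{thebibliography}
\end{document}
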